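\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\gB}{\mathbf{B}}
\newcommand{\gE}{\mathbf{E}}
\newcommand{\TC}{\mathbf{TC}}
\newcommand{\Cbr}{\mathcal{C}^{br}}
\newcommand{\gaminf}{\Gamma_{\infty}}
\newcommand{\susp}{\Sigma^{\infty}}
\newcommand{\loopinf}{\Omega^{\infty}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ev}{\operatorname{ev}}
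\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\trf}{\operatorname{trf}}

\begin{document}

\title{Finite group actions, the stable mapping class group and topological cyclic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every finite $p$-group $G$, we determine the space of maps from $BG$ to $B\gaminf^+$, the plus construction of the stable mapping class group. After $p$-completion, it is a product of looped cobordism categories of branched coverings. Its group of components is generated by actions of $G$ on surfaces, and the torsion subgroup is a sum of Bogomolov multipliers. We also show that surfaces with branch points model the topological cyclic homology of any space whose fundamental group is a finite $p$-group. This extends the coincidence between $B\gaminf^+$ and the topological cyclic homology of a point which was pointed out by Madsen. As an application, we prove that every integral cohomology class of the genus $g$ mapping class group has a stable power if and only if $g-1$ is squarefree.
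\end{abstract}

\section{Introduction and overview}

Let $\Gamma_g$ be the mapping class group of a closed oriented surface of genus $g\geq 2$, and let $\gaminf$ be the stable mapping class group. We write $\MT$ for the Madsen--Tillmann spectrum $\mathbf{MTSO}(2)$. Every bundle of closed oriented surfaces over a space $Z$ has a Pontryagin--Thom invariant in $\MT^0(Z)$ \cite{MT}, and the theorem of Madsen and Weiss \cite{MW} says that
$$\loopinf\MT\simeq \bZ\times B\gaminf^+ .$$
In particular, there is a map $\alpha_g:B\Gamma_g\to B\gaminf^+$. A cohomology class of $B\Gamma_g$, of any degree, is called \emph{stable} if it is pulled back along $\alpha_g$.

Finite groups are a standard tool for finding torsion in $B\gaminf^+$. By a \emph{$G$-surface} we mean a closed oriented smooth surface $F$ with an orientation-preserving action of a finite group $G$. The surface may be disconnected and the action may have a kernel. The bundle $EG\times_GF\to BG$ defines a class
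$$\alpha(F)\in \MT^0(BG)=\bZ\oplus[BG,B\gaminf^+].$$
Madsen and Tillmann \cite{MT} used cyclic groups to split off factors of $B\gaminf^+$. Galatius, Madsen and Tillmann \cite{GMT} used them to find the divisibility of the Miller--Morita--Mumford classes. Ebert \cite{Eb} showed that an action of the binary icosahedral group in genus $14$ produces a generator of $\pi_3(B\gaminf^+)\cong\bZ/24$, and he deduced that $H_3(B\gaminf;\bZ)\cong\bZ/12$.

Each of these arguments examines particular maps $BG\to B\gaminf^+$. Our purpose is to find all such maps, and in fact the homotopy type of the mapping space. The answer is phrased in terms of branched surfaces. To a space $X$ we attach a space $X^{br}$ with a circle action, by filling in every nonconstant loop in $X$ with a disc. It defines a tangential structure for oriented surfaces. A surface acquires such a structure from any map to $X$ which is defined outside a finite set, so for $X=BW$ from any branched Galois covering with group $W$. Let $\Cbr(X)$ be the cobordism category of surfaces with this structure and let $\gB(X)$ be its Madsen--Tillmann spectrum. Then $\Omega B\Cbr(X)\simeq\loopinf\gB(X)$ by \cite{GMTW}, and $\gB(*)=\MT$.

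For a subgroup $K\subset G$, put $W_K=N_G(K)/K$. Sums and products indexed by $(K)$ run over the conjugacy classes of subgroups. We write $\gE^{BG}$ for the spectrum of maps from $BG_+$ to a spectrum $\gE$, and the $p$-completion of $\loopinf\gE$ means $\loopinf(\gE^\wedge_p)$.

\begin{thm}\label{mapping}
Let $G$ be a finite $p$-group. There is a $p$-adic equivalence $\bigvee_{(K)}\gB(BW_K)\to\MT^{BG}$. Hence
$$\Map(BG,\bZ\times B\gaminf^+)^\wedge_p\simeq\prod_{(K)}\big(\Omega B\Cbr(BW_K)\big)^\wedge_p .$$
\end{thm}

The factors on the right also occur in algebraic $K$-theory. Let $\TC(X)$ be the topological cyclic homology of the space $X$ at the prime $p$. B\"okstedt, Hsiang and Madsen \cite{BHM} proved that $\TC(*)\simeq\bS\vee\Sigma\MT$ after $p$-completion, and Madsen \cite{Mad} asked why the same spectrum appears here and in the theory of Riemann surfaces. Steinebrunner \cite{St} pointed out that the obvious generalization to other spaces fails: surfaces with a map to $X$ give an excisive functor of $X$, and $\TC$ is not excisive. He gave a model by one-dimensional bordisms instead, for simply connected $X$. We show that surfaces do give a model, once branch points are allowed.

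\begin{thm}\label{cyclic}
Let $X$ be a connected CW complex whose fundamental group is a finite $p$-group. After $p$-completion, there is an equivalence
$$\TC(X)\simeq\susp X_+\vee\Sigma\gB(X),$$
and hence an equivalence $\loopinf\TC(X)\simeq\loopinf\susp X_+\times B\Cbr(X)$.
\end{thm}

If $W$ is a finite $p$-group, then $\TC(BW)$ computes the $p$-adic $K$-groups of the group ring $\bS^\wedge_p[W]$ \cite{Dun,HM}. The two theorems therefore give, for all $n\geq0$,
$$\pi_n\Map(BG,\bZ\times B\gaminf^+)^\wedge_p\ \oplus\ \bigoplus_{(K)}\pi^s_{n+1}(BW_{K+})^\wedge_p\ \cong\ \bigoplus_{(K)}K_{n+1}(\bS^\wedge_p[W_K];\bZ_p).$$

For $n=0$, we can say what the elements are. Let $x$ be a point of a $G$-surface $F$ and $H$ its isotropy group. Let $K$ be the kernel of the action of $H$ on $T_xF$, and let $c\in H/K\subset W_K$ be the element which rotates $T_xF$ by the angle $2\pi/|H/K|$. We call the conjugacy class of $(K,c)$ the \emph{type} of the orbit of $x$. Let $n_{K,c}(F)$ be the Euler characteristic of the set of orbits of this type. For $c\neq1$, this is a number of branch points. The \emph{branch data} of $F$ are
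$$n(F)=(n_{K,c}(F))\in\bigoplus_{(K)}\bZ[\cl(W_K)],$$
where $\cl(W)$ is the set of conjugacy classes of $W$. Finally, let $B_0(W)$ be the quotient of $H_2(BW;\bZ)$ by the classes of all maps from the torus to $BW$. This is the homological form of the Bogomolov multiplier \cite{Bog}. It vanishes for abelian groups, but for each $p$ there are $p$-groups for which it does not.

\begin{thm}\label{components}
Let $G$ be a finite $p$-group and $M(G)=\bZ_p\oplus[BG,B\gaminf^+]$. There is an exact sequence of $\bZ_p$-modules
$$0\to\bigoplus_{(K)}B_0(W_K)\to M(G)\stackrel{n}{\to}\bigoplus_{(K)}\bZ_p[\cl(W_K)]\to\bigoplus_{(K)}\big(\bZ_p/2\oplus W_K^{ab}\big)\to0 .$$
The last map is $[c]\mapsto(1,c)$, and $n(\alpha(F))=n(F)$ for every $G$-surface $F$. The classes $\alpha(F)$ generate $M(G)$.
\end{thm}

For example, $[B\bZ/p,B\gaminf^+]\cong\bZ_p^{\,p}$ and $[BQ_8,B\gaminf^+]\cong\bZ_2^{15}$. For each $K$, the sequence has the same terms as Oliver's description of the Whitehead group of $\bZ_p[W_K]$, whose torsion subgroup is $SK_1(\bZ_p[W_K])\cong B_0(W_K)$ \cite[Chapters 6--8]{Ol}. Theorem \ref{cyclic} accounts for this. For arbitrary finite groups we obtain a stable form of Nielsen realization.

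\begin{cor}\label{nielsen}
Let $G$ be a finite group, $f:BG\to B\gaminf^+$ a map and $m\geq0$. On the $m$-skeleton of $BG$, the map $f$ is homotopic to the map defined by a $G$-surface.
\end{cor}

Our last result concerns the integral cohomology of $\Gamma_g$ itself, in every genus and beyond the stable range. Let $V_1$ and $V_2$ be the vector bundles on $B\Gamma_g$ of holomorphic $1$-forms and of holomorphic quadratic differentials. Let $R_g\subset H^*(B\Gamma_g;\bZ)$ be the subring generated by their Chern classes. By the family index theorem, $R_g$ consists of stable classes (compare \cite{MT,Eb}). Cohomology classes are understood to be homogeneous.

\begin{thm}\label{powers}
Let $g\geq2$.
\begin{enumerate}
\item Every stable class in $H^*(B\Gamma_g;\bZ)$ has a power in $R_g$.
\item If $g-1$ is squarefree, then every class in $H^*(B\Gamma_g;\bZ)$ has a power in $R_g$.
\item If $g-1$ is not squarefree, then there is a class in $H^*(B\Gamma_g;\bZ)$ none of whose powers is stable.
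\end{enumerate}
\end{thm}

This is a statement about torsion, since rational classes of positive degree are nilpotent.

The proofs rest on three deep results: the Segal conjecture \cite{Car}, in the form given by May, Snaith and Zelewski \cite{MSZ}; the formula for $\TC(X)$ in \cite{BHM}; and Quillen's stratification theorem \cite{Qu}. Since we use the formula of \cite{BHM}, we do not obtain a geometric construction of the cyclotomic trace, and that part of Madsen's question is left open.

Several other ingredients have precedents. The splitting of $\TC(X)$ into $\susp X_+$ and the fiber of a transfer is known for simply connected $X$ (see \cite{BCC,St}); our contribution is to recognize this fiber as a spectrum of surfaces. The space $X^{br}$ is a variant of the classifying spaces for branched coverings of Brand \cite{Br} and of Ellenberg, Venkatesh and Westerland \cite{EVW}. Galatius and Sz\H{u}cs \cite{GS} identified the cobordism category of $G$-manifolds in terms of an equivariant spectrum, and $B_0$ is known to occur in the equivariant bordism of surfaces \cite{ASSU}. Randal-Williams \cite{RW} evaluates generalized Miller--Morita--Mumford classes on finite actions, and uses the Segal conjecture for the zeroth one. The method of Section \ref{end}, which compares the spectrum of a ring of Chern classes with Quillen's variety, is that of Green and Leary \cite{GL}.

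Section \ref{branched} introduces $\gB(X)$ and contains the proof of Theorem \ref{cyclic}. In Section \ref{maps} we prove Theorems \ref{mapping} and \ref{components} and Corollary \ref{nielsen}. Section \ref{elementary} collects the facts about actions of elementary abelian groups from which Theorem \ref{powers} is deduced in Section \ref{end}.

\section{Branched surfaces and the circle transfer}\label{branched}

A bundle $E\to Z$ of closed manifolds has a Pontryagin--Thom map from $\susp Z_+$ to the Thom spectrum of $-T_vE$, where $T_vE$ is the vertical tangent bundle. These maps are compatible with pullback and with composition of bundles. All our bundles have a compact Lie structure group, so the maps are defined over infinite complexes by taking homotopy orbits of equivariant collapse maps. For a finite covering, one gets the usual transfer. For a principal bundle under the circle group $\bT$, one gets the circle transfer $\trf:\susp Z_+\to\Sigma^{-1}\susp E_+$.

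Let $L$ be the standard representation of $\bT$ on $\bC$. For a $\bT$-space $Y$, put
$$\MT(Y)=(Y_+\wedge\bS^{-L})_{h\bT}.$$
This is the Madsen--Tillmann spectrum of the tangential structure $Y_{h\bT}\to B\bT=BSO(2)$. Such a structure on an oriented surface is a section of the associated bundle with fiber $Y$. The functor $\MT(-)$ preserves homotopy pushouts, and $\MT(*)=\MT$. The cofiber sequence $\bT_+\to\bS^0\to\bS^L$ gives the standard cofiber sequence (see \cite{Gal,GMTW})
\begin{equation}\label{cofiber}
\Sigma^{-2}\susp Y_+\simeq\MT(\bT\times Y)\longrightarrow\MT(Y)\stackrel{\omega}{\longrightarrow}\susp(Y_{h\bT})_+\stackrel{\trf}{\longrightarrow}\Sigma^{-1}\susp Y_+ .
\end{equation}

Let $\Lambda X=\Map(\bT,X)$ be the free loop space, with the action $(z\gamma)(w)=\gamma(z^{-1}w)$. We identify $X$ with the constant loops and write $\ev(\gamma)=\gamma(1)$. Let $D\subset\bC$ be the unit disc and
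$$A=(\bT\times\Lambda X)\cup(D\times X)\subset D\times\Lambda X .$$
The formula $(w,\gamma)\mapsto\gamma(w)$ defines a $\bT$-invariant map $A\to X$. We define $X^{br}$ to be the homotopy pushout of the diagram of $\bT$-spaces
$$X\longleftarrow A\longrightarrow D\times\Lambda X,$$
and we put $\gB(X)=\MT(X^{br})$.

Suppose that an oriented surface is mapped to $X$ outside a finite set, and choose disjoint round discs about the missing points. At a point inside one of the discs, record its position in the disc together with the loop in $X$ given by the boundary circle. Both are defined up to a simultaneous rotation. This is the $X^{br}$-structure mentioned in the introduction.

\begin{prop}\label{fiber}
Let $\tau=\ev\circ\trf$. There is a fiber sequence
$$\gB(X)\longrightarrow\susp(\Lambda X_{h\bT})_+\stackrel{\tau}{\longrightarrow}\Sigma^{-1}\susp X_+ .$$
\end{prop}

\textbf{Proof:} Consider the diagram of $\bT$-spaces
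$$\xymatrix{
\bT\times X\ar[r]\ar[d] & \bT\times\Lambda X\ar[r]^{e}\ar[d] & \bT\times X\ar[d]\\
D\times X\ar[r] & A\ar[r] & X,}$$
where $e(w,\gamma)=(w,\gamma(w))$. The left square is a homotopy pushout. So is the outer rectangle, because both horizontal composites are equivalences. Hence the right square is a homotopy pushout as well, and $X^{br}$ is the homotopy pushout of
$$\bT\times X\stackrel{e}{\longleftarrow}\bT\times\Lambda X\longrightarrow D\times\Lambda X .$$
Apply $\MT(-)$. The right-hand map becomes the first map of (\ref{cofiber}) for $Y=\Lambda X$, and $e$ becomes $\Sigma^{-2}\ev$. Therefore the cofiber of $\Sigma^{-2}\susp X_+\to\gB(X)$ is $\susp(\Lambda X_{h\bT})_+$, with connecting map $\ev\circ\trf$. \qed

\medskip
The space $\Lambda X_{h\bT}$ classifies principal $\bT$-bundles $P\to Z$ together with a map $P\to X$. On such a family, $\tau$ is the circle transfer of $P$ followed by the map to $X$. On framed bordism groups, it thus sends a framed manifold $Z$ to $P$, framed with the help of the circle action. If $X=BW$, we identify $\pi_0(\Lambda X_{h\bT})$ with $\cl(W)$ by taking the monodromy along the oriented fiber of $P$.

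\begin{lem}\label{pizero}
For a finite group $W$, the long exact sequence of Proposition \ref{fiber} gives an exact sequence
$$0\to B_0(W)\to\pi_0\gB(BW)\to\bZ[\cl(W)]\to\bZ/2\oplus W^{ab}\to0 ,$$
whose last map is $[c]\mapsto(1,c)$. The connecting map $\pi_2^s(BW_+)\to B_0(W)\subset\pi_0\gB(BW)$ is induced by the Hurewicz homomorphism.
\end{lem}

\textbf{Proof:} The map $\pi_0(\tau)$ sends $[c]$ to a circle with the Lie framing and monodromy $c$. This is $(\eta,c)\in\pi_1^s(BW_+)=\bZ/2\oplus W^{ab}$, where $\eta$ is the Hopf element. So $\pi_0(\tau)$ is onto.

It remains to find the cokernel of $\pi_1(\tau)$. The Hurewicz map $\pi_2^s(BW_+)\to H_2(BW;\bZ)$ is onto, since oriented surfaces can be stably framed. Its kernel comes from the $1$-skeleton of $BW$ and is therefore $\eta\cdot\pi_1^s(BW_+)$. This kernel lies in the image of $\pi_1(\tau)$, because $\pi_0(\tau)$ is onto. Finally, a principal $\bT$-bundle over a circle is a torus, and every map from a torus to $BW$ arises in this way. Hence the cokernel is $B_0(W)$. \qed

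\subsection{The proof of Theorem \ref{cyclic}}

All spectra in this subsection are $p$-completed. Define $\Delta:\Lambda X\to\Lambda X$ by $(\Delta\gamma)(w)=\gamma(w^p)$. By \cite{BHM} (see also \cite[Theorem IV.3.6]{NS}), there is a homotopy pullback square
\begin{equation}\label{bhm}
\vcenter{\xymatrix{
\TC(X)\ar[r]\ar[d] & \Sigma\susp(\Lambda X_{h\bT})_+\ar[d]^{\trf}\\
\susp\Lambda X_+\ar[r]^{1-\Delta} & \susp\Lambda X_+ .}}
\end{equation}

\begin{lem}\label{nilpotent}
If $\pi_1(X)$ is a finite $p$-group, then $\Delta$ acts nilpotently on each group $H_n(\Lambda X,X;\bF_p)$.
\end{lem}

\textbf{Proof:} The map $\Delta$ preserves the fibers of $\ev$ and fixes the constant loops. So it acts on the Leray--Serre spectral sequence
$$H_s(X;\tilde H_t(\Omega X;\bF_p))\Longrightarrow H_{s+t}(\Lambda X,X;\bF_p).$$
On the coefficients, it acts by the $p$th power map of $\Omega X$, and it suffices to show that this action is nilpotent for each $t$. Some iterate of the $p$th power map lands in the identity component $\Omega_0X$. Let $\epsilon$ be the unit for the convolution product on endomorphisms of the connected Hopf algebra $H_*(\Omega_0X;\bF_p)$. If $q$ is a power of $p$, then the $q$th power map induces $\id^{*q}=\epsilon+(\id-\epsilon)^{*q}$. This vanishes in degrees $0<t<q$. \qed

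\medskip
The constant loops and the map $\ev$ give a splitting $\susp\Lambda X_+\simeq\susp X_+\vee\mathbf C$. Since $\Delta$ is compatible with both, $1-\Delta$ is the sum of the zero map on $\susp X_+$ and a self-map of $\mathbf C$. By Lemma \ref{nilpotent}, this self-map is an isomorphism on mod $p$ homology, and so it is an equivalence. By (\ref{bhm}), $\TC(X)$ is the fiber of a map
$$\Sigma\susp(\Lambda X_{h\bT})_+\vee\susp X_+\vee\mathbf C\longrightarrow\susp X_+\vee\mathbf C$$
which is zero on the second summand and maps the third one by an equivalence to $\mathbf C$. The second summand splits off from the fiber, and dividing out $\mathbf C$ on both sides does not change the fiber. What remains is the map $\Sigma\tau$. Proposition \ref{fiber} completes the proof. \qed

\section{Maps from $BG$ to $\loopinf\MT$}\label{maps}

Let $G$ be a finite $p$-group. By (\ref{cofiber}), $\MT^{BG}$ is the fiber of the map $(\susp B\bT_+)^{BG}\to(\bS^{-1})^{BG}$ induced by the circle transfer. We first recall how the Segal conjecture describes the source and the target.

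For $K\subset G$, the set $G/K$ has commuting actions of $G$ and $W_K$. It defines a finite covering of $BW_K\times BG$. The transfer of this covering, followed by the map to a point, is a map
$$t_K:\susp(BW_K\times BG)_+\to\bS .$$
For a subgroup $H\subset G$ and a character $\chi:H\to\bT$, let $O=O_{H,\chi}=G\times_H\bT$, where $H$ acts on $\bT$ through $\chi$. This is a transitive $G\times\bT$-space on which $\bT$ acts freely. Let $\Aut(O)$ be its group of $G\times\bT$-automorphisms. Over $B\Aut(O)\times BG$ there is a finite covering with fiber $O/\bT=G/H$, and $O\to O/\bT$ defines a principal $\bT$-bundle on its total space. The transfer, followed by the classifying map of this bundle, is a map
$$s_{H,\chi}:\susp(B\Aut(O)\times BG)_+\to\susp B\bT_+ .$$

\begin{thm}[Carlsson \cite{Car}; May, Snaith and Zelewski \cite{MSZ}]\label{segal}
The adjoints of the maps $t_K$ and $s_{H,\chi}$ define $p$-adic equivalences
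$$t:\bigvee_{(K)}\susp BW_{K+}\to\bS^{BG},\qquad s:\bigvee_{(H,\chi)}\susp B\Aut(O_{H,\chi})_+\to(\susp B\bT_+)^{BG}.$$
The second sum runs over the conjugacy classes of pairs $(H,\chi)$.
\end{thm}

Here the completion theorems have been combined with the tom Dieck splitting; see also \cite{LMM,Rag}. To compute the circle transfer in these terms, we sort the pairs $(H,\chi)$ by the kernel of $\chi$.

Given $(H,\chi)$, put $K=\ker\chi$ and $m=|H/K|$. Let $c\in H/K\subset W_K$ be the element with $\chi(c)=e^{2\pi i/m}$. The assignment $(H,\chi)\mapsto(K,c)$ is a bijection onto the set of pairs with $K\subset G$ and $c\in W_K$, and it respects conjugation. All isotropy groups of $G$ on $O$ are conjugate to $K$. Thus $O^K\to O/G$ is a principal $W_K$-bundle, and
\begin{equation}\label{induced}
O\cong G/K\times_{W_K}O^K .
\end{equation}
The base $O/G$ is a circle, on which $\bT/\chi(H)$ acts simply transitively. We identify this group with $\bT$ by $z\mapsto z^m$. The monodromy of $O^K$ around $O/G$ is $c$.

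The group $\Aut(O)$ acts on all these data. So we get a principal $\bT$-bundle $P\to B\Aut(O)$ with fiber $O/G$, and a principal $W_K$-bundle on $P$. They are classified by a map
$$j_{H,\chi}:B\Aut(O)\to(\Lambda BW_K)_{h\bT}.$$
We choose the representatives $(H,\chi)$ so that their kernels are among the chosen representatives $K$.

\begin{lem}\label{loops}
The maps $j_{H,\chi}$ define a weak equivalence
$$j:\coprod_{(H,\chi)}B\Aut(O_{H,\chi})\longrightarrow\coprod_{(K)}(\Lambda BW_K)_{h\bT}.$$
\end{lem}

\textbf{Proof:} We have just seen that $j$ is bijective on components. The action on $O/G$ is a homomorphism $\Aut(O)\to\bT$. It is onto, since the scalars belong to $\Aut(O)$. Any $G$-automorphism of $O$ over $O/G$ commutes with $\bT$, by uniqueness of path lifting. By (\ref{induced}), the kernel is therefore the automorphism group of the principal bundle $O^K\to O/G$, which is the centralizer $Z(c)$ of $c$ in $W_K$. Thus $j_{H,\chi}$ is a map of fibrations over $B\bT$. On fibers, it is the usual equivalence between $BZ(c)$ and a component of $\Lambda BW_K$. \qed

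\begin{lem}\label{square}
The following square commutes up to homotopy:
$$\xymatrix{
\bigvee_{(H,\chi)}\susp B\Aut(O_{H,\chi})_+\ar[r]^-{\tau\circ j}\ar[d]_{s} & \bigvee_{(K)}\Sigma^{-1}\susp BW_{K+}\ar[d]^{\Sigma^{-1}t}\\
(\susp B\bT_+)^{BG}\ar[r]^-{\trf} & (\bS^{-1})^{BG}.}$$
\end{lem}

\textbf{Proof:} Fix $(H,\chi)$ and put $Z=B\Aut(O)\times BG$. Let $E\to Z$ be the bundle with fiber $O$. Its fibers are closed $1$-manifolds, framed by the action of $\bT$. The Pontryagin--Thom map, followed by $E\to *$, is a map $u:\susp Z_+\to\bS^{-1}$. We factor $E\to Z$ in two ways.

First, $E\to E/\bT$ is a principal $\bT$-bundle and $E/\bT\to Z$ is the covering used to define $s_{H,\chi}$. This shows that $u\simeq\trf\circ s_{H,\chi}$.

Second, $O\to O/G$ induces a covering $E\to P\times BG$, and $P\times BG\to Z$ is a principal $\bT$-bundle. The resulting framing of the fibers of $E$ differs from the previous one by the positive factor $m$. By (\ref{induced}), the covering is pulled back from the covering of $BW_K\times BG$ with fiber $G/K$. This shows that $u\simeq\Sigma^{-1}t_K\circ((\tau\circ j_{H,\chi})\wedge\id_{BG_+})$.

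The two expressions for $u$ are adjoint to the two composites in the square. \qed

\medskip
\textbf{Proof of Theorem \ref{mapping}:} By Proposition \ref{fiber} and Lemma \ref{loops}, the fiber of the upper map in Lemma \ref{square} is $\bigvee_{(K)}\gB(BW_K)$. The fiber of the lower map is $\MT^{BG}$. The vertical maps are $p$-adic equivalences by Theorem \ref{segal}, and hence so is the induced map of fibers. \qed

\subsection{Geometric interpretation}

The spectrum $\susp BG$ becomes contractible when $p$ is inverted, so the spectrum of pointed maps from $BG$ to $\MT$ is already $p$-complete. Hence $\pi_0((\MT^{BG})^\wedge_p)=M(G)$. The spectra $\gB(BW_K)$ have finitely generated homotopy groups. So Theorem \ref{mapping} and Lemma \ref{pizero} give the exact sequence of Theorem \ref{components}.

By construction, the map $n$ in that sequence is induced by $\omega:\MT\to\susp B\bT_+$. The basis element $(K,c)$ corresponds to the restriction of $s_{H,\chi}$ to $BG$, which we denote by $[H,\chi]$. We now locate the classes of $G$-surfaces.

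\begin{lem}\label{branchdata}
For every $G$-surface $F$, we have $n(\alpha(F))=n(F)$.
\end{lem}

\textbf{Proof:} The class $\omega\circ\alpha(F)$ is the Becker--Gottlieb transfer of $EG\times_GF\to BG$, followed by the classifying map of the vertical tangent bundle \cite{MT}. Call a point of $F$ special if its isotropy group acts nontrivially on its tangent plane. There are finitely many special points, and away from them $F\to F/G$ is a covering. Choose a vector field on the surface $F/G$ which has nondegenerate zeroes and is radial near the special orbits. It lifts to an invariant vector field on $F$ which is radial near the special points.

By the localization formula of Brumfiel and Madsen \cite{BM}, $\omega\circ\alpha(F)$ is a sum over the orbits of zeroes. A special orbit with isotropy group $H$ and tangent character $\chi$ contributes $[H,\chi]$, since the derivative of the field there is a positive multiple of the identity. Any other orbit, with isotropy group $K$, contributes $[K,1]$ times the index of the zero, since $K$ acts trivially near it. By the Poincar\'e--Hopf theorem, the indices of the latter orbits in a component of $F/G$ add up to the Euler characteristic of this component with the special orbits removed. \qed

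\medskip
Let $S$ be a closed oriented surface and $f:S\to BW_K$ a map, with principal bundle $\tilde S\to S$. Then $F_f=G/K\times_{W_K}\tilde S$ is a $G$-surface with orbit space $S$. Let $f_0:S\to BW_K$ be a constant map.

\begin{lem}\label{torsion}
The difference $\alpha(F_f)-\alpha(F_{f_0})$ is the element of $B_0(W_K)\subset M(G)$ represented by $f_*[S]$.
\end{lem}

\textbf{Proof:} For any spectrum $\gE$, the map $\id\wedge t_K$ has an adjoint $\nu:\gE\wedge BW_{K+}\to\gE^{BG}$, which is natural in $\gE$. Let $x_f\in\pi_0(\MT\wedge BW_{K+})$ be the Pontryagin--Thom class of $(S,f)$. The bundle $EG\times_GF_f\to BG$ is the composite of a finite covering of $S\times BG$ and the projection to $BG$. The covering is pulled back from the one which defines $t_K$, and the vertical tangent bundle is pulled back from $S$. Hence $\alpha(F_f)=\nu(x_f)$.

Both $x_f$ and $x_{f_0}$ are sent by $\omega\wedge\id$ to the Euler characteristic of $S$ in $\pi_0^s((B\bT\times BW_K)_+)=\bZ$. By (\ref{cofiber}), $x_f-x_{f_0}$ is thus the image of some $y\in\pi_2^s(BW_{K+})$ under the inclusion $\bS^{-2}\to\MT$. The Thom class $\MT\to\Sigma^{-2}H\bZ$ restricts to the unit on $\bS^{-2}$ and sends $x_f$ to $f_*[S]$. So the Hurewicz image of $y$ is $f_*[S]$. By naturality of $\nu$, the class $\nu(x_f-x_{f_0})$ is the image of $t(y)$ under $(\bS^{-2})^{BG}\to\MT^{BG}$. The last sentence of Lemma \ref{pizero} gives the claim. \qed

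\medskip
\textbf{Proof of Theorem \ref{components}:} Only the last assertion remains to be shown. Every class in $H_2(BW_K;\bZ)$ is represented by a surface. So by Lemma \ref{torsion}, the submodule generated by the classes $\alpha(F)$ contains the kernel of $n$. By Lemma \ref{branchdata}, it is now enough to show that for $W=W_K$, each element of
$$U=\ker\big(\bZ[\cl(W)]\to\bZ/2\oplus W^{ab}\big)$$
is an integral combination of branch data.

The group $U$ contains $2|W|\cdot[c]$ for all $c$. It is therefore generated by its elements $\sum n_c[c]$ with $n_c\geq0$ for all $c\neq1$. For such an element, $\prod_{c\neq1}c^{n_c}$ is a product of commutators. Hence there is a branched $W$-covering $\tilde S\to S$ of a closed oriented surface, possibly disconnected, with exactly $n_c$ branch points of monodromy $c$ for each $c\neq1$. The branch data of $G/K\times_W\tilde S$ differ from $\sum n_c[c]$ by a multiple of $[1]$. This multiple is even, because in both cases the sum of all coefficients is even. Finally, $2[1]$ is the branch datum of $G/K\times S^2$. \qed

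\medskip
\textbf{Proof of Corollary \ref{nielsen}:} Now $G$ is any finite group, and we take a model of $BG$ with finite skeleta. Regard $[BG,B\gaminf^+]$ as the reduced part of $\MT^0(BG)$. The map defined by $F$ is $\tilde\alpha(F)=\alpha(F)-\alpha(F^{triv})$, where $F^{triv}$ is $F$ with the trivial action. Let $Q$ be the image of $[BG,B\gaminf^+]$ in the finitely generated group $\MT^0(BG^{(m)})$.

Let $G_p$ be a Sylow $p$-subgroup. The transfer $\susp BG\to\bigvee_p\susp BG_p$ has a retraction, so $Q$ is generated by the images of the groups $[BG_p,B\gaminf^+]$ under transfer. Each such image is finitely generated and divisible by all primes other than $p$. It is thus a finite $p$-group. In particular, $Q$ is finite, and $p$-adic coefficients may be replaced by integers. By Theorem \ref{components}, $Q$ is generated by the transfers of the classes $\tilde\alpha(F)$ of $G_p$-surfaces. Such a transfer is equal to
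$$\tilde\alpha(G\times_{G_p}F)-\tilde\alpha(G\times_{G_p}F^{triv}).$$
So the classes of $G$-surfaces generate $Q$. They form a submonoid of this finite group, and hence they exhaust it. \qed

\section{Elementary abelian groups and their actions on a surface}\label{elementary}

In this section, $E$ is an elementary abelian $p$-group, written additively. We consider faithful holomorphic actions of $E$ on connected closed Riemann surfaces $F$ of genus $g\geq2$. Such an action defines an injection $\rho:E\to\Gamma_g$, up to conjugacy, and every injection arises in this way \cite{Ker}. The bundles $V_1$ and $V_2$ pull back to the representations $H^0(F,\Omega_F)$ and $H^0(F,\Omega_F^{2})$ of $E$, where $\Omega_F$ is the canonical bundle. The first of these is faithful \cite[Chapter V]{FK}.

The isotropy groups are cyclic, so they have order $1$ or $p$. The branch data consist of the numbers $n_c$ of branch points with monodromy $c\neq0$, and of the Euler characteristic of the free part of $F/E$. The latter is determined by $g$ and the $n_c$, by the Riemann--Hurwitz formula.

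\begin{lem}\label{eichler}
The representations $H^0(F,\Omega_F)$ and $H^0(F,\Omega_F^2)$ determine the branch data. The branch data determine the homotopy class of $\alpha_g\circ B\rho:BE\to B\gaminf^+$.
\end{lem}

\textbf{Proof:} Let $c\neq0$, and let $\zeta_x$ be the derivative of $c$ at a fixed point $x$. The holomorphic Lefschetz formula gives
$$\tr(c^*|H^0(F,\Omega_F))=1+\sum_x\frac{\zeta_x}{1-\zeta_x},\qquad\tr(c^*|H^0(F,\Omega_F^2))=\sum_x\frac{\zeta_x^2}{1-\zeta_x}.$$
The difference of the traces is $1+\sum_x\zeta_x$. The primitive $p$th roots of unity are linearly independent over $\bQ$, so this determines the number of fixed points with $\zeta_x=e^{2\pi i/p}$. That number is $n_c|E|/p$. The second assertion follows from Theorem \ref{components}, since $B_0$ vanishes for all quotients of $E$. \qed

\medskip
The next lemma is a special case of Edmonds' classification of abelian actions \cite{Edm}. We include the short proof.

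\begin{lem}\label{unique}
If $p^2$ does not divide $g-1$, then the branch data determine $\rho$ up to conjugacy.
\end{lem}

\textbf{Proof:} Take two actions with the same branch data. We may identify their orbit surfaces with one oriented surface $S$, so that the branch sets agree and each branch point $b$ has the same monodromy $c_b$ for both. Let $S_0$ be the complement of the branch set. The actions correspond to epimorphisms $\mu,\mu':H_1(S_0)\to E$, which send the small loop $\partial_b$ around $b$ to $c_b$. We need an orientation-preserving diffeomorphism of $S$ which fixes the branch points and takes $\mu$ to $\mu'$.

Let $I\subset E$ be the span of the $c_b$. A complement of $I$ acts freely on $F$, so its order divides $g-1$. Hence $E/I$ has order $1$ or $p$. The symplectic group acts transitively on the epimorphisms $H_1(S)\to\bZ/p$. After applying a diffeomorphism, we may therefore assume that $\mu\equiv\mu'$ modulo $I$, so that $\mu-\mu'\in\Hom(H_1(S),I)$.

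Pushing $b$ around a loop $\gamma$ acts on $H_1(S_0)$ by $a\mapsto a\pm(a\cdot\gamma)\partial_b$. It changes $\mu$ by the homomorphism $a\mapsto\pm(a\cdot\gamma)c_b$. These homomorphisms generate $\Hom(H_1(S),I)$. \qed

\begin{lem}\label{twoactions}
Suppose that $p^2$ divides $g-1$, and let $E=(\bZ/p)^2$. There are injections $\rho_0,\rho_1:E\to\Gamma_g$ whose images are not conjugate, such that $\alpha_g\circ B\rho_0\simeq\alpha_g\circ B\rho_1$.
\end{lem}

\textbf{Proof:} Let $S$ have genus $1+(g-1)/p^2\geq2$. Let $a_i,b_i$ be standard generators of $\pi_1(S)$, and let $e_1,e_2$ be a basis of $E$. Define $\mu_0,\mu_1:\pi_1(S)\to E$ by
$$\mu_0(a_1)=e_1,\quad\mu_0(a_2)=e_2;\qquad\mu_1(a_1)=e_1,\quad\mu_1(b_1)=e_2,$$
and by sending all other generators to zero. The corresponding coverings have genus $g$ and carry free actions $\rho_0,\rho_1$ of $E$. Their branch data agree, so $\alpha_g\circ B\rho_0\simeq\alpha_g\circ B\rho_1$ by Lemma \ref{eichler}.

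The preimage of $\rho_i(E)$ in the automorphism group of the genus $g$ surface group is $\pi_1(S)$, acting on $\ker\mu_i$ by conjugation. If the two images were conjugate, some automorphism of $\pi_1(S)$ would thus carry $\ker\mu_0$ to $\ker\mu_1$. But the cup product on $H^1(S;\bF_p)$ vanishes on the image of $\mu_0^*$ and does not vanish on the image of $\mu_1^*$. \qed

\section{Conclusion}\label{end}

We prove Theorem \ref{powers}, beginning with $\bF_p$-coefficients. Let $A=H^{even}(B\Gamma_g;\bF_p)$. Let $T\subset A$ be the subring spanned by the stable classes, and let $R\subset T$ be the image of $R_g$. A \emph{point} of one of these rings is a homomorphism to an algebraically closed field $k$ of characteristic $p$.

For an elementary abelian $p$-group $E$, put $\hat E=\Hom(E,\bT)$. The first Chern class embeds the symmetric algebra on $\hat E$ in $H^{even}(BE;\bF_p)$, and its image contains all $p$th powers. So the points of $H^{even}(BE;\bF_p)$ are the additive maps $v:\hat E\to k$. An injection $\rho:E\to\Gamma_g$ and such a map $v$ give a point $\phi_{\rho,v}$ of $A$.

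The group $\Gamma_g$ has a subgroup of finite index with a finite classifying space, so Quillen's theory applies \cite[\S\S10, 11, 14]{Qu}. We use the following facts from it.
\begin{itemize}
\item[(Q1)] The ring $A$ is finitely generated, and each of its points has the form $\phi_{\rho,v}$. After replacing $E$ by a subgroup, one can assume that $v$ is injective.
\item[(Q2)] Let $E_0,E_1\subset\Gamma_g$ be elementary abelian $p$-subgroups. If $E_1$ is not conjugate to a subgroup of $E_0$, then some class in $A$ is nilpotent on $E_0$ and not nilpotent on $E_1$.
\end{itemize}
We also need a fact from commutative algebra \cite[Appendix B]{Qu}.
\begin{itemize}
\item[(Q3)] Let $R\subset R'$ be a finite extension of finitely generated commutative $\bF_p$-algebras. If each point of $R'$ is determined by its restriction to $R$, then each $x\in R'$ satisfies $x^{p^r}\in R$ for some $r$.
\end{itemize}

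\begin{prop}\label{modp}
Every element of $T$ has a power in $R$. If $p^2$ does not divide $g-1$, then every element of $A$ has a power in $R$.
\end{prop}

\textbf{Proof:} Let $\phi=\phi_{\rho,v}$ with $v$ injective. For $i=1,2$ we have
$$\sum_j\phi(c_j(V_i))z^j=\prod_\chi(1+v(\chi)z)\in k[z],$$
where $\chi$ runs over the characters in $\rho^*V_i$, with multiplicities. Since the rank of $V_i$ is known, $\phi|_R$ determines the multiset of the values $v(\chi)$. As $\rho^*V_1$ is faithful, the values for $i=1$ generate the subgroup $v(\hat E)\subset k$.

In particular, if $\phi$ vanishes on the elements of positive degree in $R$, then $E$ is trivial and $\phi$ is the augmentation. By the Nullstellensatz and the graded Nakayama lemma, $A$ is finite over $R$. So $T$ is finite over $R$ as well, and every point of $T$ extends to $A$.

Now suppose that $\phi'=\phi_{\rho',v'}$, with $v':\hat E'\to k$ injective, agrees with $\phi$ on $R$. Then $v(\hat E)=v'(\hat E')$, so we can identify $E'$ with $E$ in such a way that $v'=v$. It follows that $\rho^*V_i\cong\rho'^*V_i$ as representations for $i=1,2$. By Lemma \ref{eichler}, $\rho$ and $\rho'$ have the same branch data, and $\phi$ and $\phi'$ agree on $T$. If $p^2$ does not divide $g-1$, then $\rho$ and $\rho'$ are conjugate by Lemma \ref{unique}, so that $\phi=\phi'$. Both claims now follow from (Q3). \qed

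\medskip
\textbf{Proof of Theorem \ref{powers}:} Let $d$ be the virtual cohomological dimension of $\Gamma_g$, and let $N$ be the index of a torsion-free subgroup of finite index. By a transfer argument, $N$ annihilates $H^n(B\Gamma_g;\bZ)$ for all $n>d$.

For the first two parts, let $x$ be an integral class of positive degree. Assume that $x$ is stable or that $g-1$ is squarefree. After passing to a power, the degree of $x$ is even and larger than $d$. Write $x=\sum_{p|N}x_p$ as the sum of its primary components. Each $x_p$ is an integer multiple of $x$, and $x^m=\sum_px_p^m$. It is therefore enough to find a power of each $x_p$ in $R_g$.

By Proposition \ref{modp}, we have $x_p^m=r+pz$ for some $m$, some $r\in R_g$ and some integral class $z$. Taking $p$-primary components, we may assume that $r$ and $z$ are $p$-primary. Then $(r+pz)^{p^b}-r^{p^b}$ is $p^{b+1}$ times a $p$-primary class of degree larger than $d$. It vanishes for large $b$, and then $x_p^{mp^b}=r^{p^b}\in R_g$.

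For the third part, let $p^2$ divide $g-1$ and take $\rho_0,\rho_1$ from Lemma \ref{twoactions}. By (Q2), there is a class $x\in A$ such that $\rho_0^*x$ is nilpotent and $\rho_1^*x$ is not. We may assume that its degree exceeds $d$. The differentials of the Bockstein spectral sequence are derivations, so $x^{p^b}$ survives the first $b$ of them. Its integral Bockstein is therefore a $p$-primary class which is divisible by $p^b$, and so it vanishes for large $b$. Thus a power of $x$ is the reduction of an integral class $y$. For large $m$, the reduction of $\rho_0^*y^m$ is zero and that of $\rho_1^*y^m$ is not. On the other hand, $\rho_0^*$ and $\rho_1^*$ agree on the ring of stable classes. Hence no power of $y$ is stable. \qed

\end{document}
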